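\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.2cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\def\E{\mathbb{E}}
\def\R{\mathbb{R}}
\def\II{\mathrm{II}}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title{A First-Stage $F$ Statistic for Nonlinear Moment Condition Models}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a statistic $F$ that measures identification strength in any smooth moment condition model. It is the squared size of the smallest distortion of the continuously updated GMM criterion that destroys identification. It has no tuning parameter, and in the homoskedastic linear model it equals the Cragg--Donald statistic. Our main result is a deterministic inequality: the $t$-statistic for any scalar parameter differs from an identification-robust score statistic by an explicit term of order $1/\sqrt F$, with constants that are the same in all models. The inequality yields a pretest and adjusted Wald intervals whose errors are bounded uniformly, without identification assumptions. In the Gaussian limit experiment it also yields a test, with model-free critical values, of the hypothesis that the Wald test over-rejects. There, the worst error of the normal approximation over all models with $k$ moments is of exact order $\min\{1,k/M\}$, where $M$ is the median of $\sqrt F$. In binary choice models with an endogenous regressor, $F$ for the causal coefficient diverges exactly when that coefficient can be estimated consistently.
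\end{abstract}

\section{Introduction}

Many empirical studies estimate the effect of an endogenous regressor on a discrete outcome, using a model such as
\begin{equation}\label{eq:intro}
y_{1i}=1[\alpha y_{2i}+x_i'\beta+u_i>0],\qquad y_{2i}=x_i'\pi+z_i'\xi+v_i .
\end{equation}
They report an estimate, a standard error, and some evidence that the instruments $z_i$ are strong enough for the usual confidence interval to be trusted. In a linear model that evidence is the first-stage $F$ statistic, whose meaning was made precise by Staiger and Stock (1997) and Stock and Yogo (2005).

Frazier, Renault, Zhang and Zhao (2020, hereafter FRZZ) ask what should replace it in \eqref{eq:intro}. They move the continuously updated GMM estimator (CUE) slightly in the direction of weakness and check whether the criterion reacts. Their test uses the structure of \eqref{eq:intro} to locate that direction, and it depends on a tuning sequence. It does not quantify the error of Wald inference, and the effect of pretesting is set aside.

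Their question is a case of a more general one. Is there a statistic that does for every moment condition model what the first-stage $F$ does for linear instrumental variables (IV) regression? We show that there is, through three contributions.

First, we define $F$ as the squared cost of the cheapest distortion of the GMM criterion under which identification fails. We prove that, in every sample and every smooth model,
\begin{equation}\label{eq:headline}
|t-K|\le \frac{(1+\sqrt2)\,S}{\sqrt F-6\sqrt S}\qquad\text{whenever }\sqrt F>6\sqrt S .
\end{equation}
Here $t$ is the $t$-statistic for a scalar function of the parameters. The statistics $S$ and $K$ are the Stock--Wright statistic and a Kleibergen score statistic at the true value, and their limiting distributions do not depend on identification. No bound on any derivative enters \eqref{eq:headline}. If the estimator stays unique and nondegenerate under large enough distortions, its $t$-statistic must be nearly normal.

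Second, we derive the statistical consequences. We bound the probability of passing the pretest and then reporting a Wald interval that misses the truth, uniformly over models and distributions. We give a closed-form adjustment of the Wald critical value that is valid at every identification strength, and a test of weak identification with chi-square critical values. In the Gaussian limit experiment we test the hypothesis that the Wald test actually over-rejects, and we show that the rate implied by \eqref{eq:headline} cannot be improved.

Third, we find the order of $F$ in model \eqref{eq:intro}. For $\alpha$ it is $n|\xi|^2$. This agrees with the finding of FRZZ that inference on $\alpha$ does not need convergence faster than $n^{1/4}$. That requirement returns, however, for the same coefficient under the common normalization $\Var(u_i)=1$. At some parameter values its $t$-statistic is not asymptotically standard normal, although all estimators are consistent and the linear first-stage $F$ diverges. Our statistic stays bounded in those cases.

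\subsection*{Measuring Identification Strength: Earlier Work and What Is New}

For linear IV regression, Stock and Yogo (2005) calibrate the statistic of Cragg and Donald (1993), and Montiel Olea and Pflueger (2013) allow for heteroskedasticity. With one instrument, Lee et al.\ (2022) adjust the $t$ critical value by a function of $F$. The surveys of Stock, Wright and Yogo (2002) and Andrews, Stock and Sun (2019) point to the lack of comparable tools for nonlinear GMM.

Several nonlinear diagnostics exist. Wright (2003) and Arellano, Hansen and Sentana (2012) test for exact failure of identification, while Inoue and Rossi (2011) take strong identification as the null. Antoine and Renault (2020), whose approach FRZZ adapt, test hypotheses on rates of convergence. Andrews and Cheng (2012) use a known source of weakness. Forneron (2024) removes the need for that knowledge with a quasi-Jacobian, which classifies asymptotic regimes using a bandwidth and a cutoff. None of these statistics comes with a model-free bound on the error of the Wald test at a given finite value.

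Two papers are closest to ours. I.~Andrews (2018) obtains two-step confidence sets for GMM with bounded coverage distortion, by checking whether a robust set lies inside the Wald set. His procedure does not test a hypothesis about the population. We obtain a single index with a population counterpart, a test about it, and a sharp rate for the normal approximation. Andrews and Mikusheva (2016b) bound minimum distance statistics through the curvature of a known manifold, and their working paper uses curvature to detect weak identification. We share their geometric view. Our results cover general GMM, where the mean of the moments is an unknown function, and they cover the $t$-statistic itself. Fully robust subvector methods, such as those of Chaudhuri and Zivot (2011) and D.~Andrews (2017), remain the natural choice when $F$ is small.

We also borrow ideas from other fields. Measuring conditioning by the distance to an ill-posed problem is standard in numerical analysis (Demmel, 1987). That unique nearest points imply bounded curvature is Federer's (1959) theory of reach. Perturbing a criterion by a linear term comes from the theory of tilt stability (Poliquin and Rockafellar, 1998). The two curvatures that we control are the intrinsic and parameter-effects curvatures of Bates and Watts (1980).

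Section 2 defines the statistic and computes it in the linear model. Section 3 gives the main inequality and the tests. Section 4 treats discrete choice, and Section 5 concludes. All proofs are in the Appendix.

\section{General Framework}

\subsection{Model and Reweighted Moments}

Let $\Theta\subset\R^p$ be open, let $g_i(\theta)\in\R^k$ be moment functions with $k\ge p$, and let $\psi(\theta)$ be the scalar parameter of interest. Put $\hat g(\theta)=n^{-1/2}\sum_i g_i(\theta)$. Let $G(\theta)$ be the $n\times k$ matrix with rows $n^{-1/2}\{g_i(\theta)-\bar g(\theta)\}'$, where $\bar g$ is the sample mean. The CUE $\hat\theta$ minimizes
\[
J(\theta)=\hat g(\theta)'\Omega(\theta)^{-1}\hat g(\theta),\qquad \Omega(\theta)=G(\theta)'G(\theta).
\]
For $h\in\R^n$, giving observation $i$ the weight $1+h_i-\bar h$ turns the moments into
\[
\hat g_h(\theta)=\hat g(\theta)+G(\theta)'h .
\]
Our definitions use only the pair $(\hat g,G)$. We therefore let $G(\theta)$ be any linear map from $\R^k$ into a separable Hilbert space $H$, with adjoint $G(\theta)'$. This covers other covariance estimators, the population, and the Gaussian limit experiment.

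\medskip
\noindent\textbf{Assumption 1:} The maps $\hat g$, $G$ and $\psi$ are twice continuously differentiable, and $\Omega(\theta)$ is nonsingular on $\Theta$.
\medskip

A \emph{root} is a pair $(a,\theta)\in H\times\Theta$ with $\hat g_a(\theta)=0$. The criterion $J(\theta)$ is the minimum of $|a|^2$ over the roots at $\theta$, as in the Euclidean likelihood view of the CUE (Antoine, Bonnal and Renault, 2007). The minimum is attained at $a(\theta)=-G(\theta)\Omega(\theta)^{-1}\hat g(\theta)$.

Write $D(a,\theta)=\partial\hat g_a(\theta)/\partial\theta'$. A root is \emph{regular} if $D(a,\theta)$ has rank $p$ and $\nabla\psi(\theta)\ne0$. At a regular root define
\[
\sigma^2(a,\theta)=\nabla\psi'(D'\Omega^{-1}D)^{-1}\nabla\psi .
\]
The $t$-statistic for the value $\theta^0$ is
\[
t=\frac{\psi(\hat\theta)-\psi(\theta^0)}{\hat\sigma},\qquad \hat\sigma=\sigma(a(\hat\theta),\hat\theta).
\]
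Thus $\hat\sigma$ is the GMM standard error computed with the Jacobian of Kleibergen (2005). For a just-identified estimator it is the usual sandwich formula. When $t$ is undefined it may be given any value.

\subsection{The Statistic}

We distort the criterion by reweighting the data and by tilting it toward larger or smaller $\psi$:
\[
J_{h,\lambda}(\theta)=\hat g_h(\theta)'\Omega(\theta)^{-1}\hat g_h(\theta)-2\lambda\psi(\theta)
=\min_{a:\ \hat g_a(\theta)=0}|a-h|^2-2\lambda\psi(\theta).
\]
Let $(a,\theta)$ be a root and let $h=a+G(\theta)\nu$ with $\nu\in\R^k$. Then $a$ attains this minimum, and $\theta$ is a stationary point of $J_{h,\lambda}$ exactly when
\begin{equation}\label{eq:foc}
D(a,\theta)'\nu=\lambda\nabla\psi(\theta).
\end{equation}
A root $(b,\tilde\theta)$ does at least as well as $(a,\theta)$ if $|b-h|^2-2\lambda\psi(\tilde\theta)\le|a-h|^2-2\lambda\psi(\theta)$, that is, if
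\begin{equation}\label{eq:tie}
|b-a|^2\le 2\big[\nu'G(\theta)'(b-a)+\lambda\{\psi(\tilde\theta)-\psi(\theta)\}\big].
\end{equation}
We call \eqref{eq:foc}--\eqref{eq:tie} with $\tilde\theta\ne\theta$ a \emph{tie}. In a tie, a solution of the distorted first-order condition fails to be the unique minimizer.

\begin{definition}\label{def:F}
A \emph{failure of identification} is any of the following:
\begin{itemize}
\item[(a)] a root $(a,\theta)$ that is not regular, with cost $|a|$;
\item[(b)] a set $\{\theta\in\Theta:J(\theta)\le r^2\}$ that is not compact, with cost $r\ge0$;
\item[(c)] a tie, with cost $\max\{|a|,|b|\}+2|G(\theta)\nu|$.
\end{itemize}
Let $R\in[0,\infty]$ be the infimum of the costs of all failures, and let $F=R^2$. In a sample where $\Omega(\theta)$ is singular for some $\theta$, set $F=0$.
\end{definition}

The statistic does not depend on $\theta^0$. It is unchanged by smooth reparameterizations of $\theta$, by affine changes of $\psi$, and by multiplying the moments by a smooth nonsingular matrix $A(\theta)$.

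\subsection{The Linear Model}

Consider linear IV regression with $k$ instruments and $p$ endogenous regressors. Let the $k\times(1+p)$ matrix $\hat Y=(\hat y,\hat X)$ hold the coefficients of the outcome and the regressors on the orthonormalized instruments, so that $\hat g(\theta)=\hat y-\hat X\theta$. Under homoskedasticity the estimated covariance of $\operatorname{vec}\hat Y$ is $\Sigma\otimes I_k$, with $\Sigma$ positive definite. This corresponds to $H=\R^{k\times(1+p)}$ and to the distorted data $(\hat y_h,\hat X_h)=\hat Y+h\Sigma^{1/2}$. Let $\Sigma_v$ be the block of $\Sigma$ that belongs to $\hat X$.

\begin{proposition}[Linear IV]\label{prop:lin}
In this model, with $\Theta=\R^p$ and any nonzero linear $\psi$,
\[
F=\lambda_{\min}\big(\Sigma_v^{-1/2}\hat X'\hat X\Sigma_v^{-1/2}\big).
\]
\end{proposition}

Hence $F/k$ is exactly the statistic tabulated by Stock and Yogo (2005). When $k=p=1$, every covariance matrix has the form $\Sigma\otimes I_k$, so a robust covariance estimate gives the robust first-stage $F$.

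\section{A Test for Weak Identification}

\subsection{Intuition}

Take $k=p=1$, $\hat g(\theta)=x-\theta$ and $G=1$. The distorted criterion $(x+h-\theta)^2-2\lambda\psi(\theta)$ has second derivative $2(1-\lambda\psi'')$. If there is no cheap tie, this must be nonnegative for both signs of $\lambda$ whenever $2|\lambda|\sigma$ is well below $R$. So $|\psi''|/\sigma$ is at most about $2/R$, and the delta method is accurate.

In general the roots form a manifold in $H$. The absence of cheap ties bounds both its curvature and the Hessian of $\psi$ on it. We join the root at $\theta^0$ to the root at $\hat\theta$ by a short path on this manifold, along which $K$ changes slowly into $t$.

\subsection{The Main Inequality}

Evaluate $\hat g$, $\Omega$, $D$, $\nabla\psi$ and $\sigma$ at the root $(a(\theta^0),\theta^0)$, and define $S=J(\theta^0)$,
\[
K=-\frac{\nabla\psi'(D'\Omega^{-1}D)^{-1}D'\Omega^{-1}\hat g}{\sigma},\qquad
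q^2=\hat g'\Omega^{-1}D(D'\Omega^{-1}D)^{-1}D'\Omega^{-1}\hat g,\qquad j^2=S-q^2,
\]
with $q,j\ge0$. Here $S$ is the statistic of Stock and Wright (2000), $q^2$ is the score statistic of Kleibergen (2005), and $K$ is its signed component for $\psi$.

\begin{theorem}[Main Inequality]\label{thm:main}
Let Assumption 1 hold, and let $\theta^0\in\Theta$ satisfy $R>6\sqrt S$. Then $J$ has a unique minimizer $\hat\theta$, the roots $(a(\theta^0),\theta^0)$ and $(a(\hat\theta),\hat\theta)$ are regular, and
\begin{equation}\label{eq:main}
|t-K|\le\frac{2q(q+j)}{R-6\sqrt S}\le\frac{(1+\sqrt2)S}{R-6\sqrt S}.
\end{equation}
Moreover, the criterion difference satisfies
\begin{equation}\label{eq:LR}
\frac{R-\sqrt S}{R+\sqrt S}\,q^2\le J(\theta^0)-J(\hat\theta)\le\frac{R-\sqrt S}{R-3\sqrt S}\,q^2 .
\end{equation}
\end{theorem}

The theorem involves no probability. By \eqref{eq:LR}, the same statistic also keeps the likelihood ratio type statistic close to $q^2$ and the overidentification statistic $J(\hat\theta)$ close to $j^2$.

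\subsection{Wald Inference after the Pretest}

Let $Z\sim N(0,I_k)$. Let $Q$ be the norm of its first $p$ coordinates and $Q_\perp$ the norm of the others. For $r,c>0$ define
\[
\Delta_r=\frac{2Q(Q+Q_\perp)}{r-6|Z|}\ \text{ if }6|Z|<r,\qquad \Delta_r=\infty\ \text{ otherwise},\qquad
\mathcal B(r,c)=\Pr(|Z_1|+\Delta_r\ge c).
\]
The function $\mathcal B$ depends on the model only through $k$ and $p$. By Lemma \ref{lem:anti}, $\mathcal B(r,c)\le\Pr(|Z_1|\ge c)+Ck/r$ for an absolute constant $C$. Below, $\Phi$ is the standard normal distribution function and $\chi^2_{1-\alpha}(d)$ is a chi-square quantile.

\medskip
\noindent\textbf{Assumption 2:} The data are i.i.d., and $g_i$ and $\psi$ are twice continuously differentiable. At $\theta^0$, $\E g_i(\theta^0)=0$ and $\Var g_i(\theta^0)$ is nonsingular. Every linear combination $f$ of the centered entries of $g_i(\theta^0)$ and $\partial g_i(\theta^0)/\partial\theta'$ satisfies $\E f^4\le B(\E f^2)^2<\infty$.
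\medskip

This restricts the distribution at the single point $\theta^0$. It contains no identification condition and no uniform law of large numbers.

\begin{theorem}[Uniform Validity]\label{thm:pre}
Fix $k$, $p$ and $B$. Let suprema run over all parameter spaces, moment functions, functions $\psi$ and distributions that satisfy Assumption 2.
\begin{itemize}
\item[(i)] For all $r,c>0$,
\[
\limsup_{n\to\infty}\,\sup\,\Pr(F>r^2,\ |t|>c)\le\mathcal B(r,c).
\]
\item[(ii)] For $\alpha_1,\alpha_2\in(0,1)$ let $x=\{\chi^2_{1-\alpha_2}(k)\}^{1/2}$ and
\[
c(F)=\Phi^{-1}(1-\alpha_1/2)+\frac{(1+\sqrt2)x^2}{\sqrt F-6x}\ \text{ if }\sqrt F>6x,\qquad c(F)=\infty\ \text{ otherwise}.
\]
Then $\limsup_{n\to\infty}\sup\Pr\{|t|>c(F)\}\le\alpha_1+\alpha_2$.
\item[(iii)] Along any sequence of such models for which $F\to\infty$ in probability, $t^2\overset{d}{\to}\chi^2(1)$.
\end{itemize}
\end{theorem}

\begin{remark}
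Part (i) accounts for the dependence between the pretest and the Wald test. It bounds the joint probability of passing and then erring, not the error conditional on passing. Part (ii) is a conservative analogue, for all smooth GMM models, of the adjustment of Lee et al.\ (2022). It allows weakly identified nuisance parameters. Its proof also allows $\alpha_2\to0$ with $n$, in which case $c(F)$ tends to the usual critical value whenever $\sqrt F/x^2\to\infty$.
\end{remark}

\subsection{The Null Hypothesis of Weak Identification}

Definition \ref{def:F} applies to the population. Take $H$ to be the space of mean-zero, square-integrable functions $a$ of one observation, and replace $\hat g_a(\theta)$ by $\sqrt n\,\E g_i(\theta)+\E[g_i(\theta)a]$. Call the resulting radius $\mu_n$. Its square generalizes the concentration parameter. Following Stock and Yogo (2005), we test
\[
\mathrm H_0:\ \mu_n\le\mu_0 .
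\]

\noindent\textbf{Assumption 3:} The data are i.i.d., and $g_i$ is twice continuously differentiable. The population version satisfies Assumption 1, and its first derivatives can be taken under the expectation. For all $\theta,\tilde\theta\in\Theta$, every linear combination $f$ of the centered entries of $g_i(\theta)$, $\partial g_i(\theta)/\partial\theta'$ and $g_i(\tilde\theta)$ satisfies $\E f^4\le B(\E f^2)^2<\infty$.
\medskip

Let $f_i(\theta,\tilde\theta)$ be a basis of these linear combinations with identity covariance matrix. It has at most $k(p+2)$ elements. Put $\hat f=n^{-1/2}\sum_i f_i$, and let $\hat V$ be the sample covariance matrix of the $f_i$.

\begin{theorem}[Size and Consistency]\label{thm:test}
Let Assumption 3 hold with fixed $k$, $p$ and $B$.
\begin{itemize}
\item[(i)] The test that rejects when $\sqrt F>\mu_0+\{\chi^2_{1-\alpha_1}(k(p+2))\}^{1/2}$ has asymptotic size at most $\alpha_1$, uniformly over all models and distributions with $\mu_n\le\mu_0$.
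\item[(ii)] Consider a sequence with $\sup_{\theta,\tilde\theta}|\hat f|=O_p(1)$ and $\sup_{\theta,\tilde\theta}\|\hat V-I\|=o_p(1)$. Then $F\to\infty$ in probability if and only if $\mu_n\to\infty$.
\end{itemize}
\end{theorem}

Under the uniformity conditions of part (ii) and Assumption 2, $\mu_n\to\infty$ therefore makes the test consistent and Wald inference valid.

\subsection{Testing Whether the Wald Test Over-Rejects}

The hypothesis of most direct interest is that the Wald test is distorted under the distribution at hand. We can test it, with no uniformity condition, in the Gaussian limit experiment for GMM (Stock and Wright, 2000; Andrews and Mikusheva, 2016a). In this experiment $\hat g$ is a Gaussian process that satisfies Assumption 1. Its covariance $G(\theta)'G(\tilde\theta)$ is known. Its mean is an unknown function that vanishes at $\theta^0$. All statements below are nonasymptotic.

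\begin{theorem}[Model-Free Critical Values and Sharp Rate]\label{thm:gauss}
In the Gaussian experiment the following hold, with absolute constants $C_0,c_0>0$.
\begin{itemize}
\item[(i)] Let $\alpha_1,\bar\alpha\in(0,1/2]$ and let $r$ satisfy $\mathcal B(r,c)<\bar\alpha$. Consider the test that rejects when
\[
\sqrt F>r+\Phi^{-1}(1-\alpha_1)-\Phi^{-1}\{\bar\alpha-\mathcal B(r,c)\}.
\]
In every model, it has level $\alpha_1$ for the null hypothesis $\Pr(|t|>c)\ge\bar\alpha$.
\item[(ii)] Let $M<\infty$ be a median of $\sqrt F$. Then $\Pr(|\sqrt F-M|>x)\le2\Phi(-x)$ for all $x\ge0$, and
\[
\sup_{x}|\Pr(t\le x)-\Phi(x)|\le C_0\,k/M .
\]
\item[(iii)] For every $k$ and every $\rho>0$ there is a just-identified model with $k$ moments in which $M\ge\rho$ and
\[
\sup_{x}|\Pr(t\le x)-\Phi(x)|\ge c_0\min\{1,k/\rho\}.
\]
\end{itemize}
\end{theorem}

Part (i) applies to any tolerance $\bar\alpha\le1/2$ above the nominal level. By part (ii), $\sqrt F\pm1.96$ is a 95\% confidence interval for $M$ in every model, and the test in (i) is consistent as $M\to\infty$. Parts (ii) and (iii) show that the normal approximation is accurate uniformly over models exactly when $M^2/k^2\to\infty$.

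\subsection{Testing Procedure}

The pretest of Theorem \ref{thm:pre} is carried out as follows.
\begin{enumerate}
\item[(1)] Compute the CUE and $\hat\sigma$.
\item[(2)] Choose a critical value $c$, a tolerance $\bar\alpha>2\Phi(-c)$, and $r$ with $\mathcal B(r,c)\le\bar\alpha$.
\item[(3)] Compute $F$, or any lower bound for it.
\item[(4)] If this exceeds $r^2$, report $\psi(\hat\theta)\pm c\hat\sigma$. Otherwise use an identification-robust method.
\end{enumerate}
Alternatively, one can skip the pretest and always report $\psi(\hat\theta)\pm c(F)\hat\sigma$.

In step (3), $a$ and $b$ can be projected on the span of the columns of $G(\theta)$, its first derivatives, and $G(\tilde\theta)$. This preserves a failure and does not raise its cost. The dimension of the minimization therefore does not grow with $n$.

\begin{remark}
Generality has a price. The minimization is not convex, and we do not study algorithms for it. The thresholds are much larger than those tailored to the linear model: for $k=p=1$, $c=1.96$ and $\bar\alpha=0.15$, step (2) gives $r^2\approx276$. Finally, a large $F$ is sufficient for normality in every model, but it need not be necessary in a particular one. Like the Cragg--Donald statistic, $F$ can be small because of a weakly identified parameter that has no bearing on $\psi$.
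\end{remark}

\section{Identification Strength in Discrete Choice Models}

We return to the control function model of FRZZ:
\[
y_{2i}=x_i'\pi+z_i'\xi+v_i,\quad \E[v_i\mid x_i,z_i]=0,\quad
\Pr(y_{1i}=1\mid y_{2i},x_i,z_i)=\Lambda(\alpha y_{2i}+x_i'\beta+\tilde\rho v_i),
\]
where $\Lambda$ is a known distribution function. We use their coordinates $\eta_1=\tilde\rho$, $\eta_2=\alpha+\tilde\rho$ and $\eta_3=\beta-\tilde\rho\pi$, and we write $\theta=(\eta_1,\zeta)$ with $\zeta=(\eta_2,\eta_3,\pi,\xi)$.

Let $w_i=(y_{2i},x_i',z_i')'$. For instrument functions $\tilde a_i=\tilde a(w_i)$ and $\tilde b_i=\tilde b(x_i,z_i)$, the moments are
\[
g_i=\begin{pmatrix}\tilde a_i\{y_{1i}-\Lambda(w_i'\gamma_1)\}\\ \tilde b_i\{y_{2i}-(x_i',z_i')\gamma_2\}\end{pmatrix},\qquad
\gamma_1=(\eta_2,\eta_3',-\eta_1\xi')',\quad\gamma_2=(\pi',\xi')'.
\]
They depend on $\theta$ only through the reduced form $\gamma(\theta)=(\gamma_1,\gamma_2)$, a structure also exploited by Magnusson (2010). The distribution and $\theta^0$ may drift with $n$.

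\medskip
\noindent\textbf{Assumption 4:} The following hold uniformly in $n$.
\begin{itemize}
\item[(i)] $\Theta$ is a bounded open box that contains points with $\xi=0$, and $\theta^0$ lies in a fixed compact subset of $\Theta$.
\item[(ii)] $\Lambda$ is twice continuously differentiable, with bounded derivatives and $\Lambda'>0$.
\item[(iii)] $\tilde a_i$ contains $w_i$, $\tilde b_i$ contains $(x_i,z_i)$, and both have bounded eighth moments.
\item[(iv)] The eigenvalues of $\E w_iw_i'$ are bounded away from zero. So are those of $\Var g_i$, for all $\gamma$ in a closed ball $\mathcal C\supset\gamma(\Theta)$.
\item[(v)] $\psi$ is a fixed function, twice continuously differentiable with nonzero gradient on the closure of $\Theta$.
\end{itemize}

Write $\psi_1$ and $\psi_{11}$ for the first two derivatives of $\psi$ in $\eta_1$, and put
\[
m_n=\sqrt n\,|\xi^0|,\qquad \omega_n=|\psi_1(\theta^0)|+|\xi^0| .
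\]

\begin{theorem}[Discrete Choice]\label{thm:dc}
Under Assumption 4 there are constants $c,C>0$ with the following properties.
\begin{itemize}
\item[(i)] If $m_n\omega_n\to\infty$, then $\Pr(\sqrt F\ge c\,m_n\omega_n)\to1$.
\item[(ii)] We always have $\sqrt F\le Cm_n+O_p(1)$. If $|\psi_1(\theta^0)|+|\psi_{11}(\theta^0)|$ is bounded away from zero, then $\sqrt F\le Cm_n\omega_n+O_p(1)$.
\item[(iii)] Suppose that Assumption 2 also holds, that $\psi_1(\theta^0)=0$, and that $|\psi_{11}(\theta^0)|$ is bounded away from zero. If $\sqrt n|\xi^0|\to\infty$ and $n^{1/4}|\xi^0|\to0$, then $F=O_p(1)$, and $t$ has the sign of $\psi_{11}(\theta^0)$ with probability tending to one.
\end{itemize}
\end{theorem}

\begin{remark}
For $\psi=\alpha=\eta_2-\eta_1$ we have $|\psi_1|=1$. Hence $F\to\infty$ if and only if $\sqrt n|\xi^0|\to\infty$, however slowly. This is the exact boundary of consistent estimation in probit and logit models. There $|(\log\Lambda)''|\le1$, so a fixed change in $\eta_1$, holding $\zeta$ constant, changes $\alpha$ at a Kullback--Leibler cost of order at most $m_n^2$. No estimator can be consistent at both parameter values if $m_n$ is bounded.
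\end{remark}

\begin{remark}
FRZZ normalize $\Var(u_i\mid v_i)=1$. Under the normalization $\Var(u_i)=1$, the probit coefficient is $\psi=\alpha/(1+\tilde\rho^2\sigma_v^2)^{1/2}$, where for simplicity we treat $\sigma_v^2=\Var(v_i)$ as known. Then
\[
\psi_1=-\frac{1+\eta_1\eta_2\sigma_v^2}{(1+\eta_1^2\sigma_v^2)^{3/2}} .
\]
This vanishes, with $\psi_{11}\ne0$, whenever $\tilde\rho(\alpha+\tilde\rho)\sigma_v^2=-1$. An example is $\alpha=2$, $\tilde\rho=-1$, $\sigma_v=1$. If $n^{-1/2}\ll|\xi^0|\ll n^{-1/4}$, the linear first-stage $F$ diverges and the CUE is consistent. Yet by part (iii) the estimate of $\psi$ in this example falls below the truth with probability tending to one. Identification strength therefore depends on which parameter is reported, and a test of consistency alone cannot certify Wald inference.
\end{remark}

\section{Conclusion}

The first-stage $F$ statistic measures how far the data are from a failure of identification. With a suitable definition of failure, that description extends to every smooth moment condition model. The resulting statistic bounds the error of Wald inference with model-free constants and at the best possible rate. It supports a pretest with a known error bound and a test of weak identification. In discrete choice models it recovers both the boundary of consistent estimation and the cases in which stronger instruments are needed. Smaller constants for particular classes of models, and certified algorithms for computing $F$, remain to be developed.

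\section*{References}
\begingroup\small
\setlength{\parindent}{0pt}\setlength{\parskip}{3pt}

Andrews, D.~W.~K. (2017). Identification-robust subvector inference. Cowles Foundation Discussion Paper.

Andrews, D.~W.~K. and X.~Cheng (2012). Estimation and inference with weak, semi-strong, and strong identification. \emph{Econometrica} 80, 2153--2211.

Andrews, D.~W.~K. and P.~Guggenberger (2017). Asymptotic size of Kleibergen's LM and conditional LR tests for moment condition models. \emph{Econometric Theory} 33, 1046--1080.

Andrews, I. (2018). Valid two-step identification-robust confidence sets for GMM. \emph{Review of Economics and Statistics} 100, 337--348.

Andrews, I. and A.~Mikusheva (2016a). Conditional inference with a functional nuisance parameter. \emph{Econometrica} 84, 1571--1612.

Andrews, I. and A.~Mikusheva (2016b). A geometric approach to nonlinear econometric models. \emph{Econometrica} 84, 1249--1264. Working paper version: A geometric approach to weakly identified econometric models, MIT, 2012.

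Andrews, I., J.~H.~Stock and L.~Sun (2019). Weak instruments in instrumental variables regression: Theory and practice. \emph{Annual Review of Economics} 11, 727--753.

Antoine, B., H.~Bonnal and E.~Renault (2007). On the efficient use of the informational content of estimating equations: Implied probabilities and Euclidean empirical likelihood. \emph{Journal of Econometrics} 138, 461--487.

Antoine, B. and E.~Renault (2020). Testing identification strength. \emph{Journal of Econometrics} 218, 271--293.

Arellano, M., L.~P.~Hansen and E.~Sentana (2012). Underidentification? \emph{Journal of Econometrics} 170, 256--280.

Bates, D.~M. and D.~G.~Watts (1980). Relative curvature measures of nonlinearity. \emph{Journal of the Royal Statistical Society B} 42, 1--25.

Borell, C. (1975). The Brunn--Minkowski inequality in Gauss space. \emph{Inventiones Mathematicae} 30, 207--216.

Chaudhuri, S. and E.~Zivot (2011). A new method of projection-based inference in GMM with weakly identified nuisance parameters. \emph{Journal of Econometrics} 164, 239--251.

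Cragg, J.~G. and S.~G.~Donald (1993). Testing identifiability and specification in instrumental variable models. \emph{Econometric Theory} 9, 222--240.

Demmel, J.~W. (1987). On condition numbers and the distance to the nearest ill-posed problem. \emph{Numerische Mathematik} 51, 251--289.

Federer, H. (1959). Curvature measures. \emph{Transactions of the American Mathematical Society} 93, 418--491.

Forneron, J.-J. (2024). Detecting identification failure in moment condition models. \emph{Journal of Econometrics} 238. arXiv:1907.13093.

Frazier, D.~T., E.~Renault, L.~Zhang and X.~Zhao (2020). Weak identification in discrete choice models. arXiv:2011.06753.

Inoue, A. and B.~Rossi (2011). Testing for weak identification in possibly nonlinear models. \emph{Journal of Econometrics} 161, 246--261.

Kleibergen, F. (2005). Testing parameters in GMM without assuming that they are identified. \emph{Econometrica} 73, 1103--1123.

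Lee, D.~S., J.~McCrary, M.~J.~Moreira and J.~Porter (2022). Valid $t$-ratio inference for IV. \emph{American Economic Review} 112, 3260--3290.

Magnusson, L.~M. (2010). Inference in limited dependent variable models robust to weak identification. \emph{Econometrics Journal} 13, S56--S79.

Montiel Olea, J.~L. and C.~Pflueger (2013). A robust test for weak instruments. \emph{Journal of Business \& Economic Statistics} 31, 358--369.

Poliquin, R.~A. and R.~T.~Rockafellar (1998). Tilt stability of a local minimum. \emph{SIAM Journal on Optimization} 8, 287--299.

Staiger, D. and J.~H.~Stock (1997). Instrumental variables regression with weak instruments. \emph{Econometrica} 65, 557--586.

Stock, J.~H. and J.~H.~Wright (2000). GMM with weak identification. \emph{Econometrica} 68, 1055--1096.

Stock, J.~H., J.~H.~Wright and M.~Yogo (2002). A survey of weak instruments and weak identification in generalized method of moments. \emph{Journal of Business \& Economic Statistics} 20, 518--529.

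Stock, J.~H. and M.~Yogo (2005). Testing for weak instruments in linear IV regression. In \emph{Identification and Inference for Econometric Models}. Cambridge University Press.

Wright, J.~H. (2003). Detecting lack of identification in GMM. \emph{Econometric Theory} 19, 322--330.

\endgroup

\appendix
\numberwithin{equation}{section}
\section{Appendix}

\subsection{Lemmas}

Lemmas \ref{lem:sec} and \ref{lem:curv} and the proof of Theorem \ref{thm:main} use only that no failure costs less than $R$. If $R=\infty$, apply them with a finite number in place of $R$ and let it grow.

At a regular root $(a,\theta)$ define
\[
u=-G\Omega^{-1}D(D'\Omega^{-1}D)^{-1}\nabla\psi,\qquad
\mathcal N=\{G\nu:D'\nu=0\},\qquad
\mathcal T=\mathcal N^\perp=\{\delta:G'\delta\in\operatorname{range}D\}.
\]
Then $u\in\mathcal T$ and $|u|=\sigma$. The solutions of \eqref{eq:foc} are exactly those with $G\nu=v-\lambda u$ for some $v\in\mathcal N$, and for them $|G\nu|^2=|v|^2+\lambda^2\sigma^2$.

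For another root $(b,\tilde\theta)$, let $N$ be the maximum of the square bracket in \eqref{eq:tie} over the solutions of \eqref{eq:foc} with $|G\nu|\le1$. That is,
\begin{equation}\label{eq:N}
N=\max\Big\{\langle v,b-a\rangle+\lambda\big[\psi(\tilde\theta)-\psi(\theta)-\langle u,b-a\rangle\big]:\ v\in\mathcal N,\ |v|^2+\lambda^2\sigma^2\le1\Big\}.
\end{equation}
Define also the remainders
\[
\mathcal E_g=G'(b-a)+D(\tilde\theta-\theta),\qquad
\mathcal E_\psi=\psi(\tilde\theta)-\psi(\theta)-\nabla\psi'(\tilde\theta-\theta).
\]

\begin{lemma}\label{lem:sec}
Let $(a,\theta)$ be a regular root and let $(b,\tilde\theta)$ be a root.
\begin{itemize}
\item[(i)] If $|a|,|b|\le s<R$, then $N\le|b-a|^2/(R-s)$.
\item[(ii)] Every tie formed from these roots satisfies $|b-a|^2\le2|G\nu|N$.
\item[(iii)] $\big|N-|\mathcal E_\psi|/\sigma\big|\le|\Omega^{-1/2}\mathcal E_g|$.
\end{itemize}
\end{lemma}

\begin{proof}
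(i) If $\tilde\theta=\theta$, then $G'(b-a)=0$ and $N=0$. So if $N>0$, then $\tilde\theta\ne\theta$. Multiplying a maximizing $(\nu,\lambda)$ by $|b-a|^2/(2N)$ gives a tie. Its cost is at most $s+|b-a|^2/N$ and at least $R$.

(ii) The bracket in \eqref{eq:tie} is linear in $(\nu,\lambda)$, so it is at most $|G\nu|N$.

(iii) By \eqref{eq:foc} the bracket equals $\nu'\mathcal E_g+\lambda\mathcal E_\psi$. On the constraint set, $|\nu'\mathcal E_g|\le|\Omega^{-1/2}\mathcal E_g|$ and $\lambda$ ranges over $[-1/\sigma,1/\sigma]$.
\end{proof}

\begin{lemma}\label{lem:curv}
Let $\mathcal M$ be the set of roots with $|a|<R$. These roots are regular, and on $\mathcal M$ the vector $a$ determines $\theta$. The set $\mathcal M$ is a $C^2$ manifold, immersed in $H$ by $(a,\theta)\mapsto a$, with tangent space $\mathcal T$. The gradient of $\psi$ on $\mathcal M$ is $u$. The second fundamental form $\II$ of $\mathcal M$ and the Riemannian Hessian of $\psi$ satisfy, for all $\delta,\tilde\delta\in\mathcal T$,
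\[
|\II(\delta,\tilde\delta)|\le\frac{2|\delta||\tilde\delta|}{R-|a|},\qquad
|\Hess\psi(\delta,\tilde\delta)|\le\frac{2\sigma|\delta||\tilde\delta|}{R-|a|}.
\]
\end{lemma}

\begin{proof}
Regularity follows from Definition \ref{def:F}(a). Two roots with the same $a$ and different $\theta$ form a tie with $\nu=0$, $\lambda=0$ and cost $|a|$, which is impossible on $\mathcal M$.

The map $(a,\theta)\mapsto\hat g_a(\theta)$ is $C^2$, and its derivative $G'$ in $a$ is onto. So $\mathcal M$ is a $C^2$ manifold, whose tangent vectors $(\delta,\vartheta)$ solve $G'\delta+D\vartheta=0$. Since $D$ has rank $p$, this means that $\delta\in\mathcal T$ and $\vartheta=-(D'\Omega^{-1}D)^{-1}D'\Omega^{-1}G'\delta$. Hence the projection to $H$ is an immersion, and $\nabla\psi'\vartheta=\langle u,\delta\rangle$.

Let $(b,\tilde\theta)$ be the point at time $\varepsilon$ of a $C^2$ curve in $\mathcal M$ that leaves $(a,\theta)$ with velocity $\delta$. For $v\in\mathcal N$,
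\[
\langle v,b-a\rangle=\tfrac{\varepsilon^2}2\langle v,\II(\delta,\delta)\rangle+o(\varepsilon^2),\qquad
\psi(\tilde\theta)-\psi(\theta)-\langle u,b-a\rangle=\tfrac{\varepsilon^2}2\Hess\psi(\delta,\delta)+o(\varepsilon^2).
\]
Apply Lemma \ref{lem:sec}(i), taking first $\lambda=0$ and then $v=0$ in \eqref{eq:N}, and let $\varepsilon\to0$. This proves both bounds when $\tilde\delta=\delta$. The forms $\langle v,\II(\cdot,\cdot)\rangle$ and $\Hess\psi$ are symmetric, so their norms equal those of their quadratic forms.
\end{proof}

\begin{lemma}\label{lem:anti}
There is an absolute constant $C$ such that $\Pr(|Z_1-x|\le\Delta_r)\le Ck/r$ for all $x\in\R$ and $r>0$.
\end{lemma}

\begin{proof}
Markov's inequality gives $\Pr(|Z|>r/16)\le16\sqrt k/r$. Suppose that $|Z|\le r/16$, so that $\Delta_r\le4|Z|^2/r$. Put $V=|Z|^2-Z_1^2$. If $|Z_1-x|\le\Delta_r$, then either $|Z_1-x|\le8V/r$ or $|Z_1-x|\le8Z_1^2/r\le|Z_1|/2$.

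Let $\phi$ be the standard normal density. Since $V$ is independent of $Z_1$, the first event has probability at most $16\phi(0)(k-1)/r$. The second forces $2|x|/3\le|Z_1|\le2|x|$ and $|Z_1-x|\le32x^2/r$. Its probability is at most $64x^2\phi(2x/3)/r$, and $x^2\phi(2x/3)$ is bounded.
\end{proof}

The next lemma is a uniform version of the limit theorem of Kleibergen (2005). Andrews and Guggenberger (2017) explain why a nearly singular Jacobian calls for care.

\begin{lemma}\label{lem:clt}
Along any sequence of models satisfying Assumption 2 with fixed $k$, $p$ and $B$, we have $(|K|,q,j)\overset{d}{\to}(|Z_1|,Q,Q_\perp)$. Here the triple is suitably defined, with $q^2+j^2=S$, when the root $(a(\theta^0),\theta^0)$ is not regular.
\end{lemma}

\begin{proof}
It suffices to find, within any subsequence, a further subsequence along which the claim holds. Let $\Omega_0=\Var g_i(\theta^0)$ and $\Gamma=\E\,\partial g_i(\theta^0)/\partial\theta'$. Write
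\[
g_i(\theta^0)=\Omega_0^{1/2}U_i,\qquad \operatorname{vec}\{\partial g_i(\theta^0)/\partial\theta'-\Gamma\}=A_1U_i+A_2W_i,
\]
where $(U_i,W_i)$ has mean zero and identity covariance. Along a subsequence its dimension is constant. Its fourth moments are bounded. Hence the normalized sums $(\hat U,\hat W)$ converge in law to independent standard normal vectors $(Z,W)$, and the sample covariance matrix, with blocks $V_{UU}$ and $V_{WU}$, converges in probability to the identity.

Put $Z_n=V_{UU}^{-1/2}\hat U$ and $W_n=\hat W-V_{WU}V_{UU}^{-1}\hat U$. Then $(Z_n,W_n)\overset{d}{\to}(Z,W)$, $S=|Z_n|^2$, and
\[
\operatorname{vec}D(a(\theta^0),\theta^0)=\sqrt n\operatorname{vec}\Gamma+A_2W_n .
\]
So $\Omega_0^{-1/2}D=L_n(W_n)$ for a deterministic affine map $L_n$. When the root is not regular, define $(K,q,j)$ from $Z_n$ as $(Z_1,Q,Q_\perp)$ is defined from $Z$. This settles subsequences on which $\nabla\psi(\theta^0)=0$, or on which $L_n$ has rank below $p$ everywhere. Assume now that neither occurs.

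Let $P(L)$ denote the orthogonal projector on the range of a matrix $L$. Let the columns of $O_n$ be a basis of $\nabla\psi(\theta^0)^\perp$. At a regular root, with $\hat L=V_{UU}^{-1/2}L_n(W_n)$,
\[
q^2=Z_n'P(\hat L)Z_n,\qquad K^2=Z_n'\{P(\hat L)-P(\hat LO_n)\}Z_n .
\]
As $T\to I$, $P(TL)-P(L)\to0$ uniformly in $L$. The factor $V_{UU}^{-1/2}$ can therefore be dropped at a cost of $o_p(1)$.

Let $\Pi_n$ be the matrix polynomial $L_n\operatorname{adj}(L_n'L_n)L_n'$, rescaled so that its coefficient vector has norm one. It has degree at most $2p$ and positive semidefinite values. Wherever $\operatorname{tr}\Pi_n>0$, the matrix $L_n$ has rank $p$ and $P(L_n)=p\,\Pi_n/\operatorname{tr}\Pi_n$. Along a subsequence, $\Pi_n$ converges to a nonzero polynomial $\Pi$ with positive semidefinite values. Then $\operatorname{tr}\Pi(w)>0$ for almost every $w$. At each such $w$, $P(L_n(w_n))$ converges to a projector $P_1(w)$ of rank $p$ whenever $w_n\to w$. In particular, the root is regular with probability tending to one.

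The same argument applied to $L_nO_n$ gives a limit $P_2(w)$ of rank $p-1$, whose range lies in that of $P_1(w)$. If $p=1$, take $P_2=0$. By the extended continuous mapping theorem,
\[
(K^2,q^2,S)\overset{d}{\to}\big(Z'\{P_1(W)-P_2(W)\}Z,\ Z'P_1(W)Z,\ |Z|^2\big).
\]
Conditioning on $W$ gives the claim.
\end{proof}

\subsection{Proofs of Main Results}

\begin{proof}[Proof of Proposition \ref{prop:lin}]
Let $|x|_v=(x'\Sigma_vx)^{1/2}$ and $\rho(h)=\min_{x\ne0}|\hat X_hx|/|x|_v$. We must show that $R=\rho(0)$. Since $|(\hat X_b-\hat X_a)x|\le|b-a||x|_v$, the function $\rho$ is 1-Lipschitz. Also $\Omega(\theta)=s^2I_k$, where $s^2=(1,-\theta')\Sigma(1,-\theta')'$.

The lower limit of $J(\theta)$ as $|\theta|\to\infty$ is $\rho(0)^2$. So the infimum of the costs of type (b) is $\rho(0)$. A root that is not regular has $\rho(a)=0$, and so $|a|\ge\rho(0)$.

It remains to consider a tie between regular roots. Put $x=\tilde\theta-\theta\ne0$. The equation $\hat g_b(\tilde\theta)=0$ reads $\hat X_bx=G(\theta)'(b-a)$. Therefore $b\ne a$ and $\rho(b)|x|_v\le s|b-a|$. Moreover, $\mathcal E_\psi=0$ and $\mathcal E_g=(\hat X_b-\hat X_a)x$. Lemma \ref{lem:sec}(iii) gives
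\[
N\le|b-a||x|_v/s\le|b-a|^2/\rho(b).
\]
By Lemma \ref{lem:sec}(ii), the tie costs at least $|b|+\rho(b)\ge\rho(0)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $\tau=\sqrt S$, $\kappa=2/(R-\tau)$ and $\eta=\kappa\tau<1$. The root $(a(\theta^0),\theta^0)$ has norm $\tau$, so it lies in $\mathcal M$. At a point of $\mathcal M$, write $a=a^\top+a^\perp$ with $a^\top\in\mathcal T$ and $a^\perp\in\mathcal N$, and put $e=u/\sigma$. These fields are $C^1$. At the initial root, direct substitution gives $|a^\top|=q$, $|a^\perp|=j$ and $-\langle e,a\rangle=K$.

\emph{Step 1: a path to the CUE.} Starting from this root, follow the unit vector field $\delta=-a^\top/|a^\top|$ on $\mathcal M\cap\{a^\top\ne0\}$ for its maximal time $\ell$. If $q=0$, set $\ell=0$. Write $q_s=|a^\top|$ and $j_s=|a^\perp|$ at time $s$, and use dots for time derivatives.

Since $d|a|^2/ds=-2q_s$, we have $|a|\le\tau$ along the path. So the bounds of Lemma \ref{lem:curv} hold with the constant $\kappa$. Differentiating $\langle a^\perp,\delta\rangle=0$ gives $\langle\dot a^\perp,\delta\rangle=-\langle a^\perp,\II(\delta,\delta)\rangle$. Together with $\dot q_s=-\langle\delta-\dot a^\perp,\delta\rangle$ and $j_s^2=|a|^2-q_s^2$, this yields
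\begin{equation}\label{eq:ode}
\dot q_s=-1-\langle a^\perp,\II(\delta,\delta)\rangle\in[-1-\eta,\,-1+\eta],\qquad
\frac{d}{ds}j_s^2=2q_s\langle a^\perp,\II(\delta,\delta)\rangle\le2\kappa q_sj_s .
\end{equation}
Consequently $\ell\le L:=q/(1-\eta)=q(R-\tau)/(R-3\tau)$.

As $s\uparrow\ell$, the vector $a$ converges to some $a^*$, because it moves at unit speed. The parameter stays in $\{J\le\tau^2\}$, which is compact by Definition \ref{def:F}(b). Each of its cluster points forms a root with $a^*$, so by Lemma \ref{lem:curv} there is only one, say $\theta^*$. Thus the path converges in $\mathcal M$. By maximality of $\ell$, $a^\top=0$ at the limit.

It follows that $a^*=-G(\theta^*)\nu$ with $D(a^*,\theta^*)'\nu=0$, and that $a^*=a(\theta^*)$. Any $\tilde\theta\ne\theta^*$ with $J(\tilde\theta)\le J(\theta^*)$ would give a tie with $h=0$, $\lambda=0$ and cost $3|a^*|\le3\tau<R$. So $\theta^*$ is the unique minimizer $\hat\theta$ of $J$.

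We also have $J(\theta^0)-J(\hat\theta)=\int_0^\ell2q_s\,ds$ and $q^2=\int_0^\ell2q_s(-\dot q_s)\,ds$. With \eqref{eq:ode}, this places the criterion difference between $q^2/(1+\eta)$ and $q^2/(1-\eta)$, which is \eqref{eq:LR}.

\emph{Step 2: interpolating between $K$ and $t$.} Along the path define
\[
T=\frac{\psi(\theta)-\psi(\theta^0)}{\sigma},\qquad Y=T-\langle e,a\rangle .
\]
At the start $Y=K$. At the end $Y=t$, because $a^*\in\mathcal N$.

The derivative $\dot u$ has tangential part $\Hess\psi(\delta,\cdot)$ and normal part $\II(\delta,u)$. Hence $\dot\sigma=\Hess\psi(\delta,e)$, and
\[
\dot T=\langle e,\delta\rangle-T\frac{\dot\sigma}{\sigma},\qquad
\dot Y=-T\frac{\dot\sigma}{\sigma}-\frac{\Hess\psi\big(\delta,\ a^\top-\langle e,a\rangle e\big)}{\sigma}-\langle\II(\delta,e),a^\perp\rangle .
\]
Lemma \ref{lem:curv} now gives
\begin{equation}\label{eq:Y}
|\dot T|\le1+\kappa|T|,\qquad |\dot Y|\le\kappa\,(|T|+q_s+j_s).
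\end{equation}

\emph{Step 3: integration.} Note that $\kappa L=2q/(R-3\tau)<2$. By \eqref{eq:ode},
\[
\int_0^\ell q_s\,ds\le\frac{qL}2,\qquad j_s\le j+\kappa\frac{qL}2=j+\frac{q^2}{R-3\tau}.
\]
Gronwall's inequality and the bound $\exp(x)-1\le x/(1-x/2)$ for $0\le x<2$ give
\[
|T|\le\frac{\exp(\kappa s)-1}{\kappa}\le\frac{s}{1-\kappa L/2}\le s\,\frac{R-3\tau}{R-4\tau},
\qquad\text{so}\qquad\int_0^\ell|T|\,ds\le\frac{qL}2\,\frac{R-\tau}{R-4\tau}.
\]
Integrating the second inequality in \eqref{eq:Y},
\[
|t-K|\le\frac{q}{R-3\tau}\Big[q\,\frac{R-\tau}{R-4\tau}+q+2j+\frac{2q^2}{R-3\tau}\Big]
\le\frac{q}{R-3\tau}\Big[q\,\frac{2R-3\tau}{R-4\tau}+2j\Big],
\]
where we used $q\le\tau$. Since $(2R-3\tau)(R-6\tau)\le2(R-3\tau)(R-4\tau)$, the right side is at most $2q(q+j)/(R-6\tau)$. Finally, $2q(q+j)\le(1+\sqrt2)(q^2+j^2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pre}]
It suffices to argue along an arbitrary sequence of models. By Theorem \ref{thm:main}, the event $\{R>r,\ |t|>c\}$ implies that
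\[
6\sqrt S\ge r\qquad\text{or}\qquad (c-|K|)(r-6\sqrt S)\le2q(q+j).
\]
This defines a closed set of values of $(|K|,q,j)$. Its probability under the limit law of Lemma \ref{lem:clt} is $\mathcal B(r,c)$, so the portmanteau theorem gives (i).

By Theorem \ref{thm:main} again, $|t|>c(F)$ implies $S>x^2$ or $|K|>\Phi^{-1}(1-\alpha_1/2)$. Lemma \ref{lem:clt} then gives (ii). If $F\to\infty$ in probability, then $t-K=o_p(1)$, which gives (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:test}]
The idea is to move a failure from the population to the sample and back.

Fix $(\theta,\tilde\theta)$. Projecting population vectors $a$ and $b$ on the span of $f_i(\theta,\tilde\theta)$ preserves the root equations, $D(a,\theta)$ and $G(\theta)'(b-a)$. It does not increase $|a|$, $|b|$ or $|b-a|$. We may therefore identify $a$ and $b$ with their coordinate vectors in the basis $f_i$.

Let $\Xi$ be the matrix with rows $n^{-1/2}(f_i-\bar f)'$, so that $\hat V=\Xi'\Xi$. Suppose that the eigenvalues of $\hat V$ lie in $[(1+\varepsilon)^{-1},1+\varepsilon]$. Put
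\[
\hat a=\Xi\hat V^{-1}(a-\hat f),\qquad \hat b=\Xi\hat V^{-1}(b-\hat f).
\]
Then $\hat f+\Xi'\hat a=a$. So the sample moments at $\theta$ and $\tilde\theta$ and the sample Jacobian at $\theta$, reweighted by $\hat a$, equal their population versions reweighted by $a$. The same holds for $\hat b$ and $b$. Moreover,
\[
|\hat a|\le(1+\varepsilon)^{1/2}(|a|+|\hat f|),\qquad |\hat b-\hat a|^2\le(1+\varepsilon)|b-a|^2,
\]
and the sample value of $|G(\theta)\nu|$ is at most $(1+\varepsilon)^{1/2}$ times its population value. Thus roots go to roots, and roots that are not regular remain so. Ties go to ties after $(\nu,\lambda)$ is multiplied by $1+\varepsilon$. A population cost $\rho$ becomes a sample cost of at most $(1+\varepsilon)^{3/2}(\rho+|\hat f|)$.

(i) Fix $\varepsilon,x>0$ and put $d=k(p+2)$. Let $A(\theta,\tilde\theta)$ be the event that the eigenvalue condition holds and $|\hat f|\le x$. The fourth moments of $f_i$ are bounded, so the central limit theorem and the law of large numbers hold along every sequence of models and pairs. Therefore, uniformly,
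\[
\Pr\{A(\theta,\tilde\theta)\}\ge\Pr\{\chi^2(d)\le x^2\}-o(1).
\]
Under the null there is a population failure with cost $\rho\le\mu_0+\varepsilon$. If it is of type (a) or (c), it involves a single deterministic pair. On the corresponding event $A$ we have $R\le(1+\varepsilon)^{3/2}(\rho+x)$.

If it is of type (b), there is a deterministic sequence $\theta_l$, with no cluster point in $\Theta$, at which the population criterion is at most $\rho^2$. By Fatou's lemma, the event that $A(\theta_l,\theta_l)$ occurs for infinitely many $l$ obeys the same probability bound. On that event the sample set $\{J\le(1+\varepsilon)(\rho+x)^2\}$ is not compact, so the same bound on $R$ holds.

To conclude, take $x^2<\chi^2_{1-\alpha_1}(d)$, choose $\varepsilon$ small, and then let $x^2\uparrow\chi^2_{1-\alpha_1}(d)$.

(ii) With probability tending to one, the eigenvalue condition holds at all pairs. The construction above then gives $R\le(1+\varepsilon)^{3/2}(\mu_n+\sup|\hat f|)$. Conversely, the map $\hat a\mapsto\hat f+\Xi'\hat a$ takes sample failures to population failures with the same estimates. So $\mu_n\le(1+\varepsilon)^{3/2}(R+\sup|\hat f|)$.
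\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gauss}]
The sets $\{R<r\}$ are analytic in the space of $C^2$ paths, so they are measurable after completion.

The matrix $D(a(\theta^0),\theta^0)$ is jointly Gaussian with $\hat g(\theta^0)$ and uncorrelated with it, hence independent of it. Condition on this matrix, and use the convention of Lemma \ref{lem:clt} when the root is not regular. It follows that $(K,q,j)$ has exactly the law of $(Z_1,Q,Q_\perp)$.

Replacing $\hat g$ by $\hat g_h$ translates every root by $-h$, so it changes $R$ by at most $|h|$. The unit ball of the Cameron--Martin space of the process is $\mathcal K=\{G(\cdot)'h:|h|\le1\}$. The Gaussian isoperimetric inequality (Borell, 1975) states that, for measurable $A$ and $x\ge0$, the set $A+x\mathcal K$ has inner probability at least $\Phi[\Phi^{-1}\{\Pr(A)\}+x]$. Therefore
\begin{equation}\label{eq:iso}
\begin{aligned}
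\Pr(R\le r+x)&\ge\Phi[\Phi^{-1}\{\Pr(R\le r)\}+x],\\
\Pr(R\ge r-x)&\ge\Phi[\Phi^{-1}\{\Pr(R\ge r)\}+x].
\end{aligned}
\end{equation}

(i) Theorem \ref{thm:main} gives $\Pr(|t|>c)\le\mathcal B(r,c)+\Pr(R\le r)$. Under the null, then, $\Pr(R\le r)\ge\bar\alpha-\mathcal B(r,c)$. Apply the first line of \eqref{eq:iso}.

(ii) The concentration bound is \eqref{eq:iso} with $r=M$. By Theorem \ref{thm:main},
\[
|\Pr(t\le x)-\Phi(x)|\le\Pr(R<M/2)+\Pr(|Z_1-x|\le\Delta_{M/2}).
\]
The first term is at most $\Phi(-M/2)$, and Lemma \ref{lem:anti} bounds the second.

(iii) Let $e_1$ be the first unit vector. Take $\Theta=\R^k\setminus\{0\}$, $G=I_k$, $\theta^0=\rho e_1$ and
\[
\hat g(\theta)=X-\theta,\qquad X=\theta^0+Z,\qquad \psi(\theta)=\theta_1/|\theta|^2 .
\]
The roots are $(\theta-X,\theta)$. All are regular, with $\sigma=|\theta|^{-2}$ and $\mathcal E_g=0$. The infimum of the costs of type (b) is $|X|$.

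Identify a plane containing $0$, $\theta$ and $\tilde\theta$ with $\mathbb C$. There the map $\theta\mapsto\theta/|\theta|^2$ is $\theta\mapsto1/\bar\theta$, and its first-order Taylor remainder has modulus $|\tilde\theta-\theta|^2/(|\theta|^2|\tilde\theta|)$. Hence $N\le|b-a|^2/|\tilde\theta|$. By Lemma \ref{lem:sec}(ii), every tie costs at least $|b|+|\tilde\theta|\ge|X|$. So $R=|X|\ge X_1$, and $M\ge\rho$.

Since $\hat\theta=X$, we have $t=X_1-|X|^2/\rho=-Z_1-|Z|^2/\rho$. Let $V=|Z|^2-Z_1^2$ and $\varepsilon=\min\{1/2,\,k/(4\rho)\}$. If $1-\varepsilon\le Z_1<1$ and $V\ge(k-1)/4$, then $|Z|^2\ge k/4$ and $t\le-1$. Also $t\le-1$ whenever $Z_1\ge1$. The Paley--Zygmund inequality gives $\Pr\{V\ge(k-1)/4\}\ge3/16$. Therefore
\[
\Pr(t\le-1)-\Phi(-1)\ge\tfrac3{16}\,\phi(1)\,\varepsilon .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dc}]
Write $m=m_n$, $\omega=\omega_n$ and $\gamma^0=\gamma(\theta^0)$. Constants do not depend on $n$, and $\asymp$ denotes equality up to such constants. Note that $\omega$ and $m/\sqrt n$ are bounded.

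\emph{Step 1: the reduced form.} Regard $\hat g$ and $G$ as functions of $\gamma\in\mathcal C$. We have $|\hat g(\gamma^0)|=O_p(1)$. The moments and their first two derivatives are bounded by $C(1+|\tilde a_i|+|\tilde b_i|)^3$. By the uniform law of large numbers, with probability tending to one the following hold on $\mathcal C$: $cI\le\Omega\le CI$, the first two derivatives of $G$ are bounded by $C$, and those of $\hat g$ are bounded by $C\sqrt n$.

The rows of $-n^{-1/2}\partial\hat g/\partial\gamma'$ that belong to the instruments $w_i$ and $(x_i,z_i)$ form a block diagonal matrix with blocks
\[
\frac1n\sum_i\Lambda'(w_i'\gamma_1)w_iw_i'\qquad\text{and}\qquad\frac1n\sum_i(x_i',z_i')'(x_i',z_i').
\]
With probability tending to one this matrix exceeds $cI$ on all of $\mathcal C$. To see this, keep only the terms with $|w_i|$ below a large constant, on which $\Lambda'$ is bounded below. We work on these events.

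Integrating along segments gives
\begin{equation}\label{eq:bilip}
|\hat g_a(\tilde\gamma)-\hat g_a(\gamma)|\asymp\sqrt n\,|\tilde\gamma-\gamma|
\end{equation}
for $a=0$. Since the derivative of $G$ is bounded, \eqref{eq:bilip} holds for all $|a|\le c_1\sqrt n$ if $c_1$ is small. Next, $\gamma(\theta)$ consists of $\zeta$ and $-\eta_1\xi$, and $\eta_1$ is bounded. So
\begin{equation}\label{eq:gam}
|\gamma(\tilde\theta)-\gamma(\theta)|\asymp|\xi||\tilde\eta_1-\eta_1|+|\tilde\zeta-\zeta| .
\end{equation}
Hence, at a root with $|a|\le c_1\sqrt n$ and $\xi\ne0$, we have $|\Omega^{-1/2}D\vartheta|\asymp\sqrt n(|\xi||\vartheta_1|+|\vartheta_\zeta|)$ for every direction $\vartheta=(\vartheta_1,\vartheta_\zeta)$. Such a root is regular. Because $\sigma=\sup_\vartheta|\nabla\psi'\vartheta|/|\Omega^{-1/2}D\vartheta|$ and $|\nabla\psi|\asymp1$,
\begin{equation}\label{eq:sig}
\sigma\asymp\frac{|\psi_1(\theta)|+|\xi|}{\sqrt n\,|\xi|}.
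\end{equation}

\emph{Step 2: the remainders.} Take two roots of norm at most $c_1\sqrt n$, with $\xi\ne0$. Put $d=|b-a|$, $\gamma=\gamma(\theta)$ and $\tilde\gamma=\gamma(\tilde\theta)$. The root equations give
\begin{equation}\label{eq:roots}
\hat g_a(\tilde\gamma)-\hat g_a(\gamma)+G(\tilde\gamma)'(b-a)=0 .
\end{equation}
By \eqref{eq:bilip} and \eqref{eq:gam}, $|\tilde\gamma-\gamma|\le Cd/\sqrt n$ and $|\tilde\theta-\theta|\le Cd/(\sqrt n|\xi|)$. In particular, $d>0$ when $\tilde\theta\ne\theta$. The Taylor remainder of the map $\gamma(\cdot)$ has norm $|\tilde\eta_1-\eta_1||\tilde\xi-\xi|$. Expanding \eqref{eq:roots} around $\gamma$ therefore gives
\begin{equation}\label{eq:rem}
\begin{aligned}
|\mathcal E_g|&\le C\big(\sqrt n|\tilde\gamma-\gamma|^2+|\tilde\gamma-\gamma|d+\sqrt n|\tilde\eta_1-\eta_1||\tilde\xi-\xi|\big)\le\frac{Cd^2}{\sqrt n|\xi|},\\
|\mathcal E_\psi|&\le C|\tilde\theta-\theta|^2\le\frac{Cd^2}{n|\xi|^2}.
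\end{aligned}
\end{equation}

\emph{Step 3: part (i).} Let $\rho=\varepsilon m\omega$ for a small constant $\varepsilon$, so that $\rho\le c_1\sqrt n$. With probability tending to one, $|\hat g(\gamma^0)|\le\rho$. By \eqref{eq:bilip}, every root with $|a|\le\rho$ then has
\[
|\gamma(\theta)-\gamma^0|\le C\rho/\sqrt n=C\varepsilon\omega|\xi^0|.
\]
By \eqref{eq:gam}, $|\theta-\theta^0|\le C\varepsilon\omega$. For small $\varepsilon$, all such $\theta$ lie in a compact subset of $\Theta$, and they satisfy $|\xi|\asymp|\xi^0|$ and $|\psi_1(\theta)|+|\xi|\ge\omega/2$. So no failure of type (a) or (b) costs less than $\rho$.

For two such roots, Lemma \ref{lem:sec}(iii), \eqref{eq:sig} and \eqref{eq:rem} give
\[
N\le\frac{Cd^2}{m}+\frac{Cd^2}{m\omega}\le\frac{C'd^2}{m\omega}.
\]
By Lemma \ref{lem:sec}(ii), a tie between them costs at least $m\omega/C'$. Any other tie costs at least $\rho$. This proves (i).

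\emph{Step 4: part (ii).} Let $\theta^*$ equal $\theta^0$ with $\xi$ replaced by zero. Then $|\gamma(\theta^*)-\gamma^0|\le C|\xi^0|$, so $J(\theta^*)^{1/2}\le Cm+O_p(1)$. At $\theta^*$ the column of $D$ that belongs to $\eta_1$ vanishes. This gives a failure of type (a) and proves the first bound.

The first bound implies the second if $\xi^0=0$ or if $\omega$ exceeds a fixed small constant. In the remaining case $|\psi_{11}(\theta^0)|\ge c$. Let $a=a(\theta^0)$, which has norm $\tau=O_p(1)$. We may assume that $\tau<\min\{R,c_1\sqrt n\}$.

Let $\tilde\theta$ be $\theta^0$ with $\eta_1$ increased by $\varepsilon$, and let $b=a-G(\tilde\theta)\Omega(\tilde\theta)^{-1}\hat g_a(\tilde\theta)$. Then $(b,\tilde\theta)$ is a root, and $d\le Cm\varepsilon$ by \eqref{eq:bilip}. For small $\varepsilon$ we have $|\mathcal E_\psi|\ge c\varepsilon^2$. Parts (i) and (iii) of Lemma \ref{lem:sec}, with \eqref{eq:sig} and \eqref{eq:rem}, give
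\[
\Big(\frac{cm}{\omega}-Cm\Big)\varepsilon^2\le N\le\frac{Cm^2\varepsilon^2}{R-\tau-d}.
\]
Since $\omega$ is small, letting $\varepsilon\to0$ gives $R\le\tau+Cm\omega$.

\emph{Step 5: part (iii).} Here $m\omega=\sqrt n|\xi^0|^2\to0$, so $F=O_p(1)$ by part (ii).

Apply part (i) and Theorems \ref{thm:main} and \ref{thm:pre}(iii) to the parameter $\eta_1$. They show that the CUE exists with probability tending to one, and that the squared $t$-statistic for $\eta_1$ converges in law to $\chi^2(1)$. Since $J(\hat\theta)\le S=O_p(1)$, \eqref{eq:bilip} gives $\hat\zeta-\zeta^0=O_p(n^{-1/2})$. In particular $|\hat\xi|\asymp|\xi^0|$, so by \eqref{eq:sig} the standard error of $\hat\eta_1$ is of exact order $1/m$. Hence $m^2(\hat\eta_1-\eta_1^0)^2$ is bounded, and bounded away from zero, in probability.

Because $\psi_1(\theta^0)=0$,
\[
\psi(\hat\theta)-\psi(\theta^0)=\tfrac12\psi_{11}(\theta^0)(\hat\eta_1-\eta_1^0)^2\{1+o_p(1)\}+O_p(n^{-1/2}).
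\]
The condition $n^{1/4}|\xi^0|\to0$ means that $n^{-1/2}=o(m^{-2})$. So the first term determines the sign with probability tending to one.
\end{proof}

\end{document}
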